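\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[left=1in,top=1in,right=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}

\begin{document}

\title{Gaussian Fluctuations of the Free Energy in\\ the Edwards--Anderson Model at All Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem for the free energy of the Edwards--Anderson spin glass with Gaussian couplings, in every dimension and at every temperature, and also for its ground state energy. The variance per site converges to a positive limit, which is continuous in the temperature and independent of the boundary condition. The free energy difference between any two of the standard boundary conditions has variance at most of surface order. By a second argument, we prove that the central limit theorem holds in total variation on every graph or hypergraph of bounded degree.
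\end{abstract}

\section{Introduction}

The Edwards--Anderson (EA) model \cite{EA} is the basic short-range model of a spin glass. For its mean field version, the Sherrington--Kirkpatrick (SK) model, the fluctuations of the free energy are now well understood. At the critical temperature, Chen and Lam \cite{CL} bounded the variance by $O((\log N)^2)$, and Du and Huang \cite{DH} showed that it equals $\frac16\log N+O(1)$ and that the limit law is Gaussian. At lower temperatures, polynomial bounds were obtained in \cite{AL}, and the order $N^{1/3}$ and the existence of a limit law in \cite{OAI}.

This note determines the fluctuations in the EA model itself. Let $V$ be a finite set and let $E$ be a family of $n$ nonempty subsets of $V$, with repetitions allowed. For $\sigma\in\{-1,+1\}^V$, write $\sigma_e=\prod_{i\in e}\sigma_i$ and consider the Hamiltonian
\[
H(\sigma)=\sum_{e\in E}J_e\sigma_e .
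\]
The couplings $J_e$ are i.i.d.\ with density $e^{-U}$, where $U\in C^2(\mathbb R)$ is even, $U''>0$, and
\[
\kappa:=\e\,\frac{1}{U''(J_e)}<\infty .
\]
The main example is the standard Gaussian law, for which $\kappa=1$. At inverse temperature $\beta>0$, the free energy and the Gibbs measure are
\[
F(\beta)=\log\sum_{\sigma}\exp\bigl(\beta H(\sigma)\bigr),\qquad G(\sigma)=\exp\bigl(\beta H(\sigma)-F(\beta)\bigr).
\]
To treat the ground state energy at the same time, we work with
\[
M(\beta)=\frac{F(\beta)}{\beta},\qquad M(\infty)=\max_\sigma H(\sigma).
\]

The EA model with free boundary condition is the case where $V=\{1,\ldots,L\}^d$, $L\ge3$, and $E$ consists of the nearest neighbor pairs. The periodic and antiperiodic boundary conditions add the terms $\pm J_{xy}\sigma_x\sigma_y$ joining opposite faces. A fixed nonrandom boundary condition $\tau$ adds $J_{xy}\tau_y\sigma_x$ for each edge $xy$ leaving the box. In every case at most $2dL^{d-1}$ terms are added. We write $M_L^b(\beta)$ for the value of $M(\beta)$ under a boundary condition $b$ from this list. Earlier work gives the following picture.

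\begin{itemize}
\item {\bf Order of fluctuations}: Wehr and Aizenman \cite{WA} proved that the variance is of order $L^d$ at every temperature. Aizenman and Wehr \cite{AW} obtained Gaussian lower bounds for the fluctuations of certain free energies defined through infinite volume states.

\item {\bf Limit laws}: Central limit theorems are available for short-range systems in which the effect of a single coupling can be shown to be local. This is so at high temperature. It was proved at all temperatures by Chatterjee \cite{CRFIM} for the random field Ising model with plus or minus boundary condition, using monotonicity, and by Lam and Sen \cite{LS} for the disordered monomer-dimer model.

\item {\bf Boundary conditions}: If $b$ and $b'$ are related by a gauge transformation, as the periodic and antiperiodic conditions are, then $M_L^b-M_L^{b'}$ has variance $O(L^{d-1})$; see \cite{NS,ANSW}. The proof rests on the fact that this difference has mean zero given the couplings inside the box.

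\item {\bf Chaos in disorder}: A small perturbation of the couplings makes the site overlap vanish \cite{CEA,CKS}, while the mean bond overlap stays positive \cite{Cchaos}.
\end{itemize}

The EA model has no monotonicity, and at low temperature it is not known whether a local spin correlation is essentially determined by the nearby couplings. To our knowledge, for $d\geq2$ both the central limit theorem and the convergence of the variance per site have remained open outside the regimes where correlations are known to decay.

Our first result settles both questions, with no assumption on the structure of the Gibbs states. Write $\sd(X)=\sqrt{\Var(X)}$, let $d_W$ be the $L^1$ Wasserstein distance, and let $Z$ be a standard Gaussian variable.

\begin{thm}\label{thm: lattice}
For every $d\geq1$ there is a function $s:(0,\infty]\to(0,\infty)$ such that the following statements hold:
\begin{enumerate}
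\item For any $\beta_0>0$ there is a constant $C$, depending only on $d$, $U$ and $\beta_0$, such that for all $\beta\in[\beta_0,\infty]$, all $L$ and all $b$,
\[
\Bigl|\frac{\sd(M_L^b(\beta))}{L^{d/2}}-s(\beta)\Bigr|\le \frac{C}{\sqrt L},\qquad
d_W\Bigl(\frac{M^b_L(\beta)-\e M^b_L(\beta)}{L^{d/2}},\,s(\beta)Z\Bigr)\le CL^{-\frac{d}{2d+2}}.
\]
\item For all $\beta\in(0,\infty]$, all $L$ and any two boundary conditions $b,b'$,
\[
\Var\bigl(M_L^b(\beta)-M_L^{b'}(\beta)\bigr)\le 8\kappa dL^{d-1}.
\]
\item The function $s$ is continuous on $(0,\infty]$, and $|\beta s(\beta)-\beta's(\beta')|\le\sqrt{\kappa d}\,|\beta-\beta'|$ for all finite $\beta,\beta'$.
\end{enumerate}
\end{thm}

Thus, in contrast with the SK model, neither the order nor the shape of the fluctuations changes at a critical temperature. The proof uses the fact that a box has a small boundary. Our second result shows that for Gaussian couplings the central limit theorem needs no geometry at all. We assume only that
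\begin{equation}\label{degree}
\sum_{e\ni i}|e|\le\Delta,\quad\forall i\in V,
\end{equation}
for some $\Delta\geq1$. This covers all graphs of bounded degree, including expanders, as well as multi-spin interactions and Gaussian random fields.

\begin{thm}\label{thm: graph}
Let the couplings be standard Gaussian, and fix $\Delta\ge1$ and $\beta_0>0$. For a model satisfying \eqref{degree} and $\beta\in[\beta_0,\infty]$, set $\overline M=(M(\beta)-\e M(\beta))/\sd(M(\beta))$. The following statements hold:
\begin{enumerate}
\item There is a constant $C$, depending only on $\Delta$ and $\beta_0$, such that
\[
d_{TV}\bigl(\overline M,Z\bigr)\le C\,\frac{\log\log n}{\log n},\quad\forall n\ge3.
\]
\item Along any sequence of such models and temperatures with $n\to\infty$, if $x_n\to\infty$ and $x_n/\sqrt n\to0$, then
\[
\lim_{n\to\infty}\frac{1}{x_n^2}\log\p\bigl(\pm\overline M\ge x_n\bigr)=-\frac12.
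\]
\end{enumerate}
\end{thm}

Both proofs use Nishimori's gauge variables $J_e\sigma_e$ \cite{Ni}. When $\sigma$ is sampled from the Gibbs measure, their joint law is log-concave. This property was combined with the Brascamp--Lieb inequality by Aronow and Lopatto \cite{AL} in their study of the SK model. We deduce from it that deleting any $m$ interactions changes $M(\beta)$ by a random variable of variance at most $\kappa m$, however far the effect of the deletion spreads. Theorem~\ref{thm: lattice} then follows by cutting the box into independent blocks.

For Theorem~\ref{thm: graph} we couple two systems whose disorders have correlation $t$, as in \cite{Cchaos,CL}. Following Chen, Dey and Panchenko \cite{CDP}, Stein's method reduces the problem to the concentration of their overlap. For small $t$, we represent the overlap configuration as a log-concave mixture of high temperature Ising models, in the spirit of Bauerschmidt and Bodineau \cite{BB}. We then reach every $t<1$ by analytic continuation, which plays the role of Chatterjee's interpolation inequality \cite{Cchaos}. The outcome, Lemma~\ref{lem: all t}, is that the bond overlap is self-averaging under any fixed perturbation of the disorder.

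\section{Proof of Theorem~\ref{thm: lattice}}

We recall the Brascamp--Lieb inequality \cite[Theorem~4.1]{BL}. If a random vector $X$ has density $e^{-\Phi}$, where $\Phi\in C^2$ and $\nabla^2\Phi$ is positive definite, then for $f\in C^1$ with $f(X)\in L^2$,
\begin{equation}\label{BL}
\Var\bigl(f(X)\bigr)\le\e\bigl[\nabla f(X)^T\bigl(\nabla^2\Phi(X)\bigr)^{-1}\nabla f(X)\bigr].
\end{equation}
For $a\in\mathbb R^E$, define
\[
F_a=\log\sum_\sigma\exp\Bigl(\sum_{e\in E}a_eJ_e\sigma_e\Bigr),
\]
and let $G_a$ and $\la\cdot\ra_a$ be the corresponding Gibbs measure and Gibbs expectation. The Euclidean norm is denoted by $|\cdot|$.

\begin{lem}\label{lem: lipschitz}
For any $V$, $E$ and $a,a'\in\mathbb R^E$, we have $\Var(F_{a'}-F_a)\le\kappa|a'-a|^2$.
\end{lem}

\begin{proof}
For $u\in\mathbb R^E$, set
\[
w_a(u)=\frac{\exp\bigl(\sum_ea_eu_e\bigr)}{\sum_\tau\exp\bigl(\sum_ea_eu_e\tau_e\bigr)}.
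\]
Since the logarithm of the denominator is convex, $w_a$ is log-concave. Replacing $\tau$ by $(\sigma_i\tau_i)_{i\in V}$ in the sum gives
\begin{equation}\label{gauge}
G_a(\sigma)=w_a\bigl((J_e\sigma_e)_{e\in E}\bigr),\quad\forall\sigma.
\end{equation}
Now sample $J$, then sample $\sigma$ from $G_a$, and put $u_e=J_e\sigma_e$. By \eqref{gauge} and the evenness of $U$, the vector $u$ has density
\[
2^{|V|}\,w_a(u)\prod_ee^{-U(u_e)}.
\]
The Hessian of the negative logarithm of this density dominates the diagonal matrix with entries $U''(u_e)$. Moreover, $U''(u_e)=U''(J_e)$. Hence \eqref{BL} yields, for every $c\in\mathbb R^E$,
\[
\Var\Bigl(\sum_ec_eu_e\Bigr)\le\sum_ec_e^2\,\e\frac1{U''(J_e)}=\kappa|c|^2.
\]
Taking the conditional expectation given $J$ does not increase the variance. Therefore
\begin{equation}\label{energy}
\sd\Bigl(\Bigl\la\sum_ec_eJ_e\sigma_e\Bigr\ra_a\Bigr)\le\sqrt\kappa\,|c|,\quad\forall a,c\in\mathbb R^E.
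\end{equation}
Finally, with $c=a'-a$,
\[
F_{a'}-F_a=\int_0^1\Bigl\la\sum_ec_eJ_e\sigma_e\Bigr\ra_{a+rc}dr,
\]
and the lemma follows from \eqref{energy} and Minkowski's inequality.
\end{proof}

In particular, if $M'(\beta)$ is obtained from $M(\beta)$ by deleting $m$ terms $\pm J_e\sigma_e$ from the Hamiltonian, then
\begin{equation}\label{delete}
\sd\bigl(M(\beta)-M'(\beta)\bigr)\le\sqrt{\kappa m},\quad\forall\beta\in(0,\infty].
\end{equation}
Here and below, the case $\beta=\infty$ follows by taking a limit with $V$ and $E$ fixed, since
\begin{equation}\label{zero}
0\le M(\beta)-M(\infty)\le\frac{|V|\log2}{\beta}.
\end{equation}

The next lemma is essentially contained in \cite{WA}. We include a proof to show that the constants are uniform.

\begin{lem}\label{lem: moments}
Assume \eqref{degree} and let $\beta\in[\beta_0,\infty]$. There are $c,C>0$, depending only on $\Delta$, $U$ and $\beta_0$, such that $M=M(\beta)$ satisfies
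\[
\Var(M)\ge cn,\qquad\e(M-\e M)^4\le Cn^2.
\]
\end{lem}

\begin{proof}
Assume $\beta<\infty$. The function $M$ is $1$-Lipschitz in each coupling. If the couplings are revealed one at a time, the martingale differences of $M$ are thus bounded by $|J_e|+\e|J_e|$. Log-concave laws have moments of all orders, so Burkholder's inequality gives the second bound.

For the first, let $\varphi_e(x)=\e[M\,|\,J_e=x]$. By independence, $\Var(M)\ge\sum_e\Var(\varphi_e(J_e))$. Fix $e$ and $i\in e$, and pair each configuration with the one obtained by flipping the spin at $i$. Within a pair, one configuration has $x\sigma_e=|x|$, and the remaining part of the Hamiltonian varies by at most $2\sum_{f\ni i,\,f\neq e}|J_f|$. It follows that
\[
|x|-2\Delta\,\e|J_e|-\frac{\log2}{\beta}\le\varphi_e(x)-\varphi_e(0)\le|x|.
\]
With $x_0=2\Delta\,\e|J_e|+\beta_0^{-1}+2$, we obtain $\varphi_e(x)-\varphi_e(y)\ge1$ whenever $|x|\ge x_0$ and $|y|\le1$. Consequently, $\Var(\varphi_e(J_e))\ge\p(|J_e|\ge x_0)\,\p(|J_e|\le1)>0$.
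\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: lattice}]
Write $M_L$ for the value under the free boundary condition. By \eqref{delete},
\begin{equation}\label{boundary}
\sd\bigl(M_L^b-M_L\bigr)\le\sqrt{2\kappa dL^{d-1}},
\end{equation}
and the second assertion follows from the triangle inequality.

Next, set $s_L(\beta)=L^{-d/2}\sd(M_L(\beta))$. A box of side $pL$ splits into $p^d$ independent copies of the box of side $L$ after the deletion of at most $d(pL)^d/L$ edges. Hence \eqref{delete} gives $|s_{pL}-s_L|\le\sqrt{\kappa d/L}$ for every integer $p\geq1$. Comparing both $s_L$ and $s_{L'}$ with $s_{LL'}$, we see that $(s_L)$ is a Cauchy sequence. Its limit $s$ satisfies
\begin{equation}\label{limit}
|s_L(\beta)-s(\beta)|\le\sqrt{\kappa d/L},\quad\forall\beta\in(0,\infty],
\end{equation}
and is positive by Lemma~\ref{lem: moments}. Together with \eqref{boundary}, this proves the first estimate of the first assertion.

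Each $s_L$ is continuous on $(0,\infty]$ by Lemma~\ref{lem: lipschitz} and \eqref{zero}, so $s$ is continuous by \eqref{limit}. Lemma~\ref{lem: lipschitz} also gives $|\beta s_L(\beta)-\beta's_L(\beta')|\le\sqrt{\kappa d}\,|\beta-\beta'|$. Letting $L\to\infty$ proves the third assertion.

It remains to bound the Wasserstein distance. Let $p=\lfloor L^{1/(d+1)}\rfloor$, and divide $\{1,\ldots,L\}$ into $p$ intervals whose lengths differ by at most one. This divides the box into $p^d$ blocks. For each block $B$, let $M_B$ be the value of $M(\beta)$ in $B$ with free boundary condition, and set
\[
X_B=\frac{M_B-\e M_B}{L^{d/2}},\qquad S=\sum_BX_B,\qquad X=\frac{M^b_L-\e M_L^b}{L^{d/2}}.
\]
The sum $\sum_BM_B$ is obtained from $M_L^b$ by deleting at most $2dpL^{d-1}$ terms. By \eqref{delete} and the estimate already proved for $\sd(X)$,
\begin{equation}\label{blocks}
\e|X-S|+|\sd(S)-s(\beta)|\le C\sqrt{p/L}.
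\end{equation}
The variables $X_B$ are independent. The blocks contain at least $dL^d/2$ edges in total, and each contains at most $d(2L/p)^d$. Lemma~\ref{lem: moments} therefore gives $\Var(S)\ge c$ and $\e|X_B|^3\le Cp^{-3d/2}$. By the $L^1$ Berry--Esseen theorem for independent summands (see \cite[Chapters~3 and~4]{CGS}),
\[
d_W\bigl(S,\sd(S)Z\bigr)\le\frac{C}{\Var(S)}\sum_B\e|X_B|^3\le Cp^{-d/2}.
\]
Combining this with \eqref{blocks}, we conclude that
\[
d_W\bigl(X,s(\beta)Z\bigr)\le C\bigl(\sqrt{p/L}+p^{-d/2}\bigr)\le CL^{-\frac d{2d+2}}.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm: graph}}

Throughout this section, the couplings are standard Gaussian, \eqref{degree} holds, and $\beta<\infty$ unless stated otherwise. In the three lemmas, the constants depend only on $\Delta$.

For $t\in[-1,1]$, let $(J_e,J_e')_{e\in E}$ be independent pairs of standard Gaussian variables with correlation $t$. Given these, sample $\sigma$ and $\rho$ independently from the Gibbs measures with couplings $J$ and $J'$. The overlap configuration and the bond overlap are
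\[
\eta=(\sigma_i\rho_i)_{i\in V},\qquad Q_t=\sum_{e\in E}\eta_e.
\]
We write $\|\cdot\|_p$ for the $L^p$ norm with respect to all of this randomness. For $0<x\le4$, define
\[
\ell(x)=\log\frac{100}{x}>3,\qquad\varepsilon(x)=\frac{\log\ell(x)}{\ell(x)}.
\]
We start with a standard high temperature estimate.

\begin{lem}\label{lem: dobrushin}
Let $K\in\mathbb R^E$ satisfy $\max_e|K_e|\le1/(2\Delta)$. Under the probability measure on $\{-1,+1\}^V$ proportional to $\exp(\sum_eK_e\eta_e)$, the covariance matrix $\Gamma$ of $(\eta_e)_{e\in E}$ has operator norm at most $2\Delta^2$.
\end{lem}

\begin{proof}
Flipping the spin at $j\neq i$ changes the conditional law of $\eta_i$ by at most $\sum_{e\ni i,j}|K_e|$ in total variation. These bounds form a symmetric matrix whose row sums are at most $1/2$. By path coupling, the Glauber dynamics contracts the Hamming distance by the factor $1-1/(2|V|)$, so its spectral gap is at least $1/(2|V|)$; see \cite[Theorems~14.6 and~13.1]{LP}. This means that $\Var(f)\le2\sum_i\e\Var_i(f)$, where $\Var_i$ is the conditional variance given all spins other than $\eta_i$. For $f=\sum_ec_e\eta_e$, we get
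\[
\Var(f)\le2\sum_{i\in V}\Bigl(\sum_{e\ni i}|c_e|\Bigr)^2\le2\Delta\sum_e|e|\,c_e^2\le2\Delta^2|c|^2.\qedhere
\]
\end{proof}

\begin{lem}\label{lem: small t}
Let $1\le k\le4n$ be an integer, and set $\ell=\ell(k/n)$ and $t_0=1/(128\Delta\ell)$. Then
\[
\|Q_t-\e Q_t\|_{2k}\le C\sqrt{kn},\quad\forall t\in[-t_0,t_0].
\]
\end{lem}

\begin{proof}
Write $Q=Q_t$, $R=2\sqrt\ell$ and $\theta=t/(1-t^2)$, so that
\begin{equation}\label{theta}
|\theta|\le\frac1{16\Delta R^2}.
\end{equation}
Choose an odd function $\chi\in C^2(\mathbb R)$ with $\chi(x)=x$ on $[-R,R]$ and
\[
|\chi|\le2R,\qquad0\le\chi'\le1,\qquad|\chi''|\le2/R.
\]
Let $\hat\p$ be the law under which the pairs $(J_e,J_e')$ are independent with density proportional to
\[
\exp\Bigl(-\frac{x^2+y^2}{2(1-t^2)}+\theta\chi(x)\chi(y)\Bigr),
\]
while $\sigma$ and $\rho$ are sampled as before. The original law $\p$ corresponds to $xy$ in place of $\chi(x)\chi(y)$.

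\smallskip
{\it Step 1: Concentration under $\hat\p$.} For $|\lambda|\le1/(4\Delta)$, let $\hat\p_\lambda$ be the probability measure proportional to $e^{\lambda Q}\hat\p$. Put $u_e=J_e\sigma_e$ and $u'_e=J_e'\rho_e$, and let $w$ be the log-concave function $w_a$ from the proof of Lemma~\ref{lem: lipschitz} with all $a_e=\beta$. Since $\chi$ is odd, we have $\chi(J_e)\chi(J_e')=\chi(u_e)\chi(u_e')\eta_e$. By \eqref{gauge}, the density of $(u,u',\eta)$ under $\hat\p_\lambda$ is therefore proportional to
\[
w(u)w(u')\exp\Bigl(-\frac{|u|^2+|u'|^2}{2(1-t^2)}+\sum_eK_e\eta_e\Bigr),\qquad K_e:=\lambda+\theta\chi(u_e)\chi(u_e').
\]
By \eqref{theta}, $|K_e|\le1/(2\Delta)$. So, given $(u,u')$, the law of $\eta$ is the measure of Lemma~\ref{lem: dobrushin}. The density of $(u,u')$ is proportional to $e^{-\Phi}$, where
\[
\Phi=-\log w(u)-\log w(u')+\frac{|u|^2+|u'|^2}{2(1-t^2)}-\Psi,\qquad\Psi:=\log\sum_\eta\exp\Bigl(\sum_eK_e\eta_e\Bigr).
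\]
Let a dot denote differentiation in $(u,u')$ along a unit vector $(v,v')$. The bounds on $\chi$ give
\[
\dot K_e^2\le8\theta^2R^2(v_e^2+v_e'^2),\qquad|\ddot K_e|\le5|\theta|(v_e^2+v_e'^2).
\]
Using Lemma~\ref{lem: dobrushin} and \eqref{theta}, we obtain
\[
\ddot\Psi\le\dot K^T\Gamma\dot K+\sum_e|\ddot K_e|\le16\Delta^2\theta^2R^2+5|\theta|\le\frac12.
\]
Hence $\nabla^2\Phi\ge\frac12I$.

Let $q(u,u')$ be the conditional mean of $Q$ given $(u,u')$. Then $\dot q=\sum_{e,f}\Gamma_{ef}\dot K_f$, so that
\[
|\nabla q|^2\le4\Delta^4n\cdot8\theta^2R^2\le\Delta^2n/8.
\]
By \eqref{BL}, the variance of $q$ is at most $\Delta^2n/4$. By Lemma~\ref{lem: dobrushin}, the conditional variance of $Q$ is at most $2\Delta^2n$. Thus the variance of $Q$ under $\hat\p_\lambda$ is at most $3\Delta^2n$. This variance is the second derivative of $\log\hat\e e^{\lambda Q}$, and so
\[
\log\hat\e\exp\bigl(\lambda(Q-\hat\e Q)\bigr)\le\tfrac32\Delta^2n\lambda^2,\quad\forall|\lambda|\le\frac1{4\Delta}.
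\]
For $0\le x\le2n$, we may take $\lambda=\pm x/(8\Delta^2n)$ to get
\[
\hat\p\bigl(|Q-\hat\e Q|\ge x\bigr)\le2\exp\Bigl(-\frac{x^2}{10\Delta^2n}\Bigr).
\]
For $x>2n$, the left side is zero. Integrating the tail gives
\begin{equation}\label{hat}
\hat\e|Q-\hat\e Q|^{4k}\le(Ckn)^{2k}.
\end{equation}

{\it Step 2: Return to $\p$.} Fix $e$ and set $D=\theta\bigl(J_eJ_e'-\chi(J_e)\chi(J_e')\bigr)$. This vanishes unless $\max(|J_e|,|J_e'|)>R$, an event of $\p$-probability at most $2e^{-R^2/2}$. Also, $2|D|\le(J_e^2+J_e'^2)/8$, which implies $\e e^{2|D|}\le\sqrt2$. The Cauchy--Schwarz inequality then gives $\e e^{\pm D}\le1+2e^{-R^2/4}=1+2e^{-\ell}$. The two laws have the same conditional distribution given the couplings, so
\[
\hat\e\Bigl(\frac{d\p}{d\hat\p}\Bigr)^2=\bigl(\e e^{D}\,\e e^{-D}\bigr)^n\le\exp\bigl(4ne^{-\ell}\bigr)\le e^k.
\]
By the Cauchy--Schwarz inequality and \eqref{hat}, $\e|Q-\hat\e Q|^{2k}\le e^{k/2}(Ckn)^k$. Since $\|Q-\e Q\|_{2k}\le2\|Q-\hat\e Q\|_{2k}$, the lemma follows.
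\end{proof}

\begin{lem}\label{lem: all t}
For every integer $1\le k\le4n$,
\[
\|Q_t-\e Q_t\|_{2k}\le Cn\exp\Bigl(-\frac{c(1-t)}{\varepsilon(k/n)}\Bigr),\quad\forall t\in[0,1].
\]
\end{lem}

\begin{proof}
For $e_1,\ldots,e_j\in E$, let $\phi(J)$ be the Gibbs expectation of $\sigma_{e_1}\cdots\sigma_{e_j}$. Then
\[
\e\,\eta_{e_1}\cdots\eta_{e_j}=\e\,\phi(J)\phi(J')=\sum_{r\ge0}t^r\,\e\phi_r^2,
\]
where $\phi_r$ is the degree $r$ part of the Hermite expansion of $\phi$. As $|\phi|\leq1$, it follows that $\e Q_t^j$ is a power series in $t$ with nonnegative coefficients whose sum is at most $n^j$. By the binomial theorem,
\[
f(t):=(2n)^{-2k}\,\e(Q_t-\e Q_t)^{2k}
\]
extends to a function that is analytic in the unit disc, continuous on its closure, and bounded there by $1$. Let $\ell$ and $t_0$ be as in Lemma~\ref{lem: small t}. That lemma gives $|f|\le\delta^{2k}$ on $[-t_0,t_0]$, where $\delta=C_1e^{-\ell/2}$ and $C_1\ge1$ depends only on $\Delta$. We claim that
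\begin{equation}\label{two constants}
|f(t)|^{1/(2k)}\le\delta^{(1-t)/(6A)},\quad\forall t\in[0,1],\qquad\text{where }A=\log\frac{2e}{t_0}.
\end{equation}

We may assume that $\delta<1$. Consider
\[
h(z)=\frac1{2t_0}\int_{-t_0}^{t_0}\log\Bigl|\frac{1-yz}{z-y}\Bigr|\,dy.
\]
This function is continuous on the closed disc, harmonic off $[-t_0,t_0]$, and zero on the unit circle. Since $|1-yz|\le2$ and $|z-y|\ge|\mathrm{Re}\,z-y|$, we have $h\le\log2+1+\log(1/t_0)=A$. Therefore
\[
\log|f|-2k(\log\delta)\,\frac hA
\]
is subharmonic in the slit disc and nonpositive on both the circle and the slit. By the maximum principle, it is nonpositive everywhere. For $t\in[0,1]$ and $|y|\le1/2$,
\[
\log\Bigl|\frac{1-yt}{t-y}\Bigr|\ge\frac12\Bigl(1-\frac{(t-y)^2}{(1-yt)^2}\Bigr)=\frac{(1-t^2)(1-y^2)}{2(1-yt)^2}\ge\frac{1-t}6.
\]
Hence $h(t)\ge(1-t)/6$, which proves \eqref{two constants}. Finally, $A\le C\log\ell$, and the right side of \eqref{two constants} is at most $C_1\exp(-(1-t)\ell/(12A))$.
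\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: graph}]
Write $M=M(\beta)$ and define
\[
T=\int_0^1\e[Q_t\,|\,J]\,dt.
\]
The derivative of $M$ in $J_e$ is the Gibbs expectation of $\sigma_e$, so $\nabla M(J)\cdot\nabla M(J')=\e[Q_t\,|\,J,J']$. The Gaussian covariance formula (see \cite{Cstein,Cchaos}) now gives
\begin{equation}\label{stein}
\e\bigl[(M-\e M)g(M)\bigr]=\e\bigl[g'(M)T\bigr]
\end{equation}
for $g\in C^1$ with $g'$ of at most exponential growth. In particular, $\e T=\Var(M)$. By the inequalities of Minkowski and Jensen and by Lemma~\ref{lem: all t},
\begin{equation}\label{T}
\|T-\e T\|_{2k}\le\int_0^1\|Q_t-\e Q_t\|_{2k}\,dt\le Cn\,\varepsilon(k/n),\quad\forall\,1\le k\le4n.
\end{equation}
Stein's method \cite[Section~5]{Cstein} turns \eqref{stein} into the bound
\[
d_{TV}\bigl(\overline M,Z\bigr)\le\frac{2\,\e|T-\e T|}{\Var(M)}.
\]
The first assertion follows from \eqref{T} with $k=1$ and Lemma~\ref{lem: moments}. It extends to $\beta=\infty$ by \eqref{zero}, because the total variation distance is lower semicontinuous under weak convergence.

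For the second assertion, let $\psi(\lambda)=\log\e e^{\lambda(M-\e M)}$. Fix $0<|\lambda|\le1$ and set $k=\lceil\lambda^2n\rceil$. For $|\mu|\le|\lambda|$, put $Y=e^{\mu M}/\e e^{\mu M}$. Then \eqref{stein} gives $\psi'(\mu)=\mu\,\e[YT]$. Since $|\nabla M|^2\le n$, Gaussian concentration and Jensen's inequality give $\|Y\|_2\le e^{\mu^2n}\le e^k$. Hence, by \eqref{T},
\[
\bigl|\e[YT]-\Var(M)\bigr|\le\bigl(\e\bigl[Y|T-\e T|^{2k}\bigr]\bigr)^{\frac1{2k}}\le\|Y\|_2^{\frac1{2k}}\,\|T-\e T\|_{4k}\le Cn\,\varepsilon(2k/n).
\]
Integrating in $\mu$, we obtain
\[
\Bigl|\psi(\lambda)-\frac{\lambda^2}2\Var(M)\Bigr|\le C\lambda^2n\,\varepsilon\Bigl(\frac{2\lceil\lambda^2n\rceil}{n}\Bigr),
\]
and this also holds for $\beta=\infty$ by \eqref{zero}. Now fix $y\ne0$ and take $\lambda=yx_n/\sd(M)$. By Lemma~\ref{lem: moments}, $\lambda\to0$ and $\lambda^2n=O(x_n^2)$. Consequently,
\[
\lim_{n\to\infty}\frac1{x_n^2}\log\e\exp\bigl(yx_n\overline M\bigr)=\frac{y^2}2,
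\]
and the G\"artner--Ellis theorem completes the proof.
\end{proof}

\begin{rem}\rm
Both the symmetry and the log-concavity of the couplings are used in Lemma~\ref{lem: lipschitz} and Lemma~\ref{lem: small t}. Our results therefore do not cover $\pm1$ couplings, couplings with nonzero mean, or a deterministic external field. We also do not expect the rates of convergence in the two theorems to be optimal.
\end{rem}

\end{document}
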